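\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\oo}{\mathfrak o}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\Pw}{\mathcal P(\mathbf w)}
\newcommand{\eps}{\varepsilon}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\begin{center}
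{\LARGE\bf Nondeformability and singular degenerations\\[2mm]
of weighted projective spaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip

{\small
\hspace{0.1\linewidth}
\begin{minipage}[t]{0.75\linewidth}
{\bf Abstract}\\
A weighted projective space is the quotient of $\A^n\setminus 0$ by
an action of $\Gm$ with positive weights $w_1,\dots,w_n$. As an
orbifold, or as a stack, it is smooth and proper. By a theorem of
Siu, a smooth limit of complex projective spaces is a projective
space, even when the limit is not assumed to be K\"ahler. We prove
the same for all weighted projective spaces, both in holomorphic
families of orbifolds and in families of tame stacks over an
arbitrary discrete valuation ring. In the algebraic setting we show
more: a non-trivial degeneration with geometrically integral special
fibre is singular at some point whose stabilizer has order at least
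$\max w_i$. In particular, a graded domain which is a flat limit of
polynomial rings never has an isolated singularity.
\end{minipage}
}

\tableofcontents

\section{Introduction}

\subsection{Nondeformability of the projective space}

Consider a smooth proper family over a disc, with all fibres over the
punctured disc isomorphic to a given manifold $S$. One says that $S$
is {\bf nondeformable} if in every such family the central fibre is
isomorphic to $S$ as well. Local rigidity does not imply this
property: $\PP^1\times\PP^1$ degenerates to a Hirzebruch surface.

Kodaira and Spencer asked whether $\PP^n$ is nondeformable
(\cite{KS}). For a K\"ahler central fibre this follows from
\cite{HK}. The difficulty is that the limit of $\cO(1)$ has no
apparent reason to be ample, and a limit of lines might contain
components of degree zero or of negative degree. The problem was
solved by Y.-T. Siu (\cite{Siu}), and its analogue for quadrics by
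J.-M. Hwang (\cite{Hwang}). The other irreducible Hermitian symmetric
spaces of compact type were treated in \cite{HM} under the K\"ahler
assumption. For recent results on manifolds of non-negative Kodaira
dimension, see \cite{Li}.

\subsection{Weighted projective spaces}

Throughout the paper, $n\geq 2$, and
$\mathbf w=(w_1\leq\dots\leq w_n)$ is a collection of positive
integers. The largest weight is denoted by $w:=w_n$.

\begin{definition}
Let $W:=\A^n\setminus 0$, with the $\Gm$-action
$a\cdot z=(a^{w_1}z_1,\dots,a^{w_n}z_n)$. The quotient stack
$\Pw:=[W/\Gm]$ is called {\bf the weighted projective space}.
\end{definition}

In this paper we solve the Kodaira--Spencer problem for $\Pw$. To our
knowledge, it has not been settled in the literature. No projectivity
or K\"ahler assumption is made in the following two theorems.

\begin{theorem}\label{orbifold}
Let $\cX\to\Delta$ be a proper holomorphic submersion from a complex
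orbifold to a disc. Assume that $\cX_s\cong\Pw$ for all $s\neq0$.
Then $\cX_0\cong\Pw$.
\end{theorem}

Recall that an algebraic stack with finite inertia is {\bf tame} if
its stabilizers are linearly reductive (\cite{AOV}). In
characteristic zero this condition is automatic.

\begin{theorem}\label{tame}
Let $R$ be a discrete valuation ring, of arbitrary equal or mixed
characteristic, and $\cX$ a smooth proper tame stack over $R$ with
generic fibre $\Pw$. Then $\cX\cong\Pw_R$.
\end{theorem}

When all weights are 1, Theorem \ref{orbifold} is Siu's theorem,
which is not used in our proof. Theorem \ref{tame} is false without
tameness (Example \ref{wild}).

\subsection{Singular degenerations}

Weighted projective spaces have many singular degenerations. Our main
result, Theorem \ref{main}, tells where their singularities must be.
Consider a degeneration of $\Pw$ of the form $[Y/\Gm]$, with
geometrically integral special fibre. If it is smooth at the points
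whose stabilizer has order at least $w$, then it is trivial. When the
largest weight occurs only once, $\Pw$ has just one such point. As a
consequence, we obtain a restriction on graded degenerations of
polynomial rings (Corollary \ref{rings}).

The proof takes place on the punctured cone $Y$, and starts from the
limit of the translations along the coordinate of largest weight.
Limits of vector fields are the main tool in \cite{Siu}, and orbits
of limiting additive actions are used in \cite{Hwang}. The idea of
recognizing the projective space by a derivation of negative weight
on its cone is due to Mori--Sumihiro and Wahl (\cite{MS},
\cite{Wahl}), whose results require an ample line bundle. The orbits
which we follow are rational curves with one orbifold point. Such
curves were studied on Fano orbifolds by Li and Zhou (\cite{LZ}), who
proposed a conjectural characterization of weighted projective spaces
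in these terms.

In place of ampleness we use the classical fact that fixed points of
diagonalizable groups persist in smooth families. It is applied
twice: first to bound the order of the orbifold point, and then to a
dilation centered away from the vertex of the cone.

\section{Seifert families}

This section contains the definitions, several examples, and the
general facts needed later. From now on, $R$ is a discrete valuation
ring with uniformizer $\pi$, fraction field $K$ and residue field
$k$.

\subsection{Seifert families and their stabilizers}

\begin{definition}
A {\bf Seifert family} over $R$ is a separated algebraic space $Y$,
flat and of finite type over $R$, with an action of $\Gm$ such that
the stack $[Y/\Gm]$ is proper over $R$.
\end{definition}

The stabilizer of a geometric point of $Y$ is finite, hence equal to
$\mu_r$ for some $r\geq1$. We call $r$ {\bf the order} of this point.
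Isomorphisms of Seifert families are always equivariant. The basic
example is $W_R$, where the order of every point divides one of the
$w_i$.

We shall use the valuative criterion of properness in the following
form (\cite[Th\'eor\`eme 7.10]{LMB}).

\begin{theorem}\label{valuative}
Let $Y$ be a Seifert family, with $k$ algebraically closed, and
$\gamma$ a point of $Y_k$ with values in $F=k((t))$. Then there exist
a finite extension $F'$ of $F$ and $a\in F'^*$ such that
$a\cdot\gamma$ extends to the valuation ring of $F'$.
\end{theorem}

We also need the purity of the ramification locus
(\cite[Tag 0EA4]{Stacks}).

\begin{theorem}\label{purity}
A morphism of finite type from a normal Noetherian scheme to a
regular scheme, which is \'etale at all points of codimension at most
one, is \'etale.
\end{theorem}

\subsection{Examples of degenerations}

The next examples explain the assumptions in Theorems \ref{main} and
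\ref{tame}.

\begin{example}
Let $Y$ be the complement of the origin in
\[
\Spec R[x_1,\dots,x_5]/(x_1x_2+x_3^2-\pi x_4),
\]
with weights $(1,1,1,2,2)$. Then $Y_K\cong W_K$ for
$\mathbf w=(1,1,1,2)$. The special fibre is geometrically integral
and singular, and it has no points of order greater than $w=2$.
Therefore, it is not enough to require smoothness at the points of
order strictly greater than $w$.
\end{example}

\begin{example}
Assume that $w>1$ and $\gcd(w_1,\dots,w_n)=1$. Blow up $W_R$ along a
free orbit in the special fibre. The result is a Seifert family with
reducible special fibre, smooth at all points of order at least $w$.
\end{example}

\begin{example}\label{wild}
Let $R=\Z_{(2)}$ or $\Z_{(3)}$. The moduli stack
$\overline{\mathcal M}_{1,1}$ is smooth and proper over $R$, with
generic fibre $\mathcal P(4,6)$. Its special fibre is not a weighted
projective space, because the supersingular elliptic curve has a
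non-abelian automorphism group.
\end{example}

\subsection{Fixed sections}

Let $R$ be complete, let $\oo$ be a ring of formal power series in
$n$ variables over $R$, and $\m$ its maximal ideal.

\begin{definition}
A {\bf formal grading} of $\oo$ by an abelian group $\Lambda$ is a
compatible system of $\Lambda$-gradings of the $R$-algebras
$\oo/\m^N$, with $R$ in degree zero. An element of $\oo$ is
{\bf homogeneous} of degree $\lambda$ if its images in all $\oo/\m^N$
are.
\end{definition}

The following lemma is a form of the smoothness of fixed loci
(cf.\ \cite{Iversen}).

\begin{lemma}\label{fixed}
For any formal grading of $\oo$, there is a local homomorphism of
$R$-algebras $q:\oo\to R$ which vanishes on all homogeneous elements
of non-zero degree.
\end{lemma}

\noindent{\bf Proof:}
Choose a homogeneous basis of $\m/(\m^2+\pi\oo)$. Lifting it to $\m$
and taking the components of the appropriate degrees, we obtain
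homogeneous elements $t_i\in\m$ with $\oo=R[[t_1,\dots,t_n]]$. Set
$q(t_i)=0$. The $t_i$ generate a homogeneous ideal of $\oo/\m^N$, and
the quotient $R/\pi^N$ lies in degree zero. Hence $q$ maps a
homogeneous element of non-zero degree into $\pi^NR$, for all $N$.
\qed

\section{Degenerations of weighted projective spaces}

\subsection{Main result: the triviality criterion}

\begin{theorem}\label{main}
Let $Y$ be a Seifert family over a discrete valuation ring $R$, with
$Y_K\cong W_K$. Assume that $Y_k$ is geometrically integral, and that
$Y$ is smooth over $R$ at every point of $Y_k$ of order at least $w$.
Then $Y\cong W_R$.
\end{theorem}

The proof has four steps, which occupy the rest of this section. We
identify $Y_K$ with $W_K$, with coordinates $z_1,\dots,z_n$.

\medskip

\noindent{\bf Step 1: the limit of translations.}
For a suitable $c\in K^*$, the translations $z_n\mapsto z_n+cT$
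extend to a formal flow on $Y$, which is non-trivial on $Y_k$.

\medskip

\noindent{\bf Step 2: a fixed point at infinity.}
An orbit of this flow in $Y_k$, rescaled by $T^{-m/r}$ for some
coprime $m,r>0$, converges to a point $y$ as $T\to\infty$. The group
$\mu_r$ fixes $y$, and the regularity of the flow gives $mw\leq r$.
Thus $Y$ is smooth at $y$, and Lemma \ref{fixed} gives $r\leq w$. The
resulting equality means that $y$ is fixed by the weighted dilations
centered at $(0,\dots,0,c)$.

\medskip

\noindent{\bf Step 3: homogeneous coordinates.}
By Lemma \ref{fixed} again, the center of these dilations specializes
to $y$. Formal coordinates at $y$ which are homogeneous for the
dilations are then polynomials, and they generate $\Gamma(Y,\cO)$.

\medskip

\noindent{\bf Step 4: the isomorphism.}
By purity, these generators identify $Y$ with $W_R$.

\subsection{Proof of Step 1: the limit of translations}

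Since $Y_K$ is normal and $Y_k$ is reduced, $Y$ is normal. The
generic point $\eta$ of $Y_k$ has codimension one, so it has a
neighbourhood which is a scheme (\cite[Tag 0ADD]{Stacks}). Its local
ring $\cO_\eta\subset K(z)$ is a discrete valuation ring with
uniformizer $\pi$. Denote the valuation by $v$. As $n\geq2$, we have
$\Gamma(Y_K,\cO)=K[z]$, and
\[
A:=\Gamma(Y,\cO)=\{f\in K[z]\ :\ v(f)\geq0\}.
\]
This is a graded $R$-algebra. We prove Theorem \ref{main} in the
following form.

\medskip

\noindent$(\star)$\ \ {\it $A$ is a polynomial ring on homogeneous
generators of weights $w_1,\dots,w_n$, and $Y\to\Spec A$ is an
isomorphism onto the complement of the origin.}

\medskip

It is enough to check $(\star)$ after a faithfully flat extension
$R\to R'$ of discrete valuation rings. Indeed, the formation of $A$
commutes with such an extension. If $A\otimes R'$ is polynomial, then
$A_+/A_+^2$ is free of rank $n$, and the lifts of a homogeneous basis
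generate $A$ freely. The second assertion of $(\star)$ descends as
well. Therefore {\it we assume that $R$ is complete and $k$ is
algebraically closed.}

The ring $\cO_\eta$ is a localization of a finitely generated
$R$-algebra. Write its generators as fractions $g/h$, with $g,h\in A$
and $v(h)=0$. Take the non-zero homogeneous components of all these
$g$ and $h$, together with the $z_i$, and rescale them by powers of
$\pi$. We obtain homogeneous $f_1,\dots,f_l\in A$ with $v(f_i)=0$,
such that $B:=R[f_1,\dots,f_l]$ satisfies
\begin{equation}\label{B}
B\otimes K=K[z],\qquad B_\p=\cO_\eta,\qquad
\text{where }\p:=B\cap\pi A .
\end{equation}

\begin{lemma}\label{translation}
After adjoining a root of $\pi$ to $R$, there is $c\in K^*$ such that
\[
\tau_T(f):=f(z_1,\dots,z_{n-1},z_n+cT)
\]
maps $\cO_\eta$ to $\cO_\eta[[T]]$ and $A$ to $A[T]$. Moreover, for
some $i$ the polynomial $\tau_T(f_i)$ is non-constant in $T$ modulo
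$\pi A[T]$.
\end{lemma}

\noindent{\bf Proof:}
Write $f_i(z_1,\dots,z_n+T)=\sum_jf_{ij}T^j$. Let $\nu$ be the
maximum of $-v(f_{ij})/j$ over all $i$ and all $j\geq1$ with
$f_{ij}\neq0$. After adjoining a root of $\pi$, which preserves
\eqref{B}, we can choose $c$ with $v(c)=\nu$. Then
$\tau_T(B)\subset A[T]$, and the last assertion holds.

If $h\in B\setminus\p$, then $\tau_T(h)$ has constant term $h$, so it
is a unit of $\cO_\eta[[T]]$. By \eqref{B},
$\tau_T(\cO_\eta)\subset\cO_\eta[[T]]$. Finally,
$A=\cO_\eta\cap K[z]$. \qed

\begin{lemma}\label{flow}
The translations extend to a formal flow on $Y$. In other words, for
every $R$-algebra $C$ and every nilpotent $S\in C$ there is a map
$\Phi_S:Y(C)\to Y(C)$, functorial in $(C,S)$, such that
$f\circ\Phi_S=\tau_S(f)$ for $f\in A$, and
\begin{equation}\label{commute}
\Phi_0=\mathrm{id},\qquad \Phi_S\Phi_{S'}=\Phi_{S+S'},\qquad
a\cdot\Phi_S(x)=\Phi_{a^wS}(a\cdot x).
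\end{equation}
\end{lemma}

\noindent{\bf Proof:}
Let $Y'$ be an affine scheme, \'etale over $Y$. By \'etaleness,
$\tau_T$ lifts uniquely to a homomorphism
$\cO(Y'_K)\to\cO(Y'_K)[[T]]$ which is the identity modulo $T$. In the
same way it lifts from $\cO_\eta$ to the local rings of $Y'$ at the
generic points of $Y'_k$. The lifts agree on the function fields, by
uniqueness. Since $Y'$ is normal, $\cO(Y')$ is mapped to
$\cO(Y')[[T]]$. These homomorphisms glue to morphisms
$Y\times\Spec R[T]/(T^N)\to Y$. The identities \eqref{commute} hold
over $K$, hence over $R$, because $Y$ is flat and separated. \qed

\subsection{Proof of Step 2: a fixed point at infinity}

For $u\in C$ with $u-1$ nilpotent, and $x\in Y(C)$, define
\[
u*x:=\Phi_{1-u^w}(u\cdot x).
\]
By \eqref{commute}, this is an action of the formal multiplicative
group on $Y$. We call it {\bf the shifted action}. In the coordinates
\begin{equation}\label{shifted}
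z'_i:=z_i\quad(i<n),\qquad z'_n:=z_n-c,
\end{equation}
it is given by $z_i'\mapsto u^{w_i}z_i'$.

\begin{proposition}\label{infinity}
There is a point $y\in Y(k)$, fixed by the shifted action, at which
$Y$ is smooth over $R$.
\end{proposition}

\noindent{\bf Proof:}
{\it The orbit.} By \eqref{B}, the morphism $\varphi:Y\to\Spec B$ is
an open immersion on a neighbourhood $U$ of $\eta$. By Lemma
\ref{translation}, there exist $x\in U(k)$ and a homogeneous
$f\in B$, of some weight $e$, such that $P(T):=\tau_T(f)(x)\in k[T]$
is non-constant.

The homomorphism $g\mapsto\tau_T(g)(x)$ defines a morphism
$\A^1_k\to\Spec B$, which sends $0$ to $\varphi(x)$. Its generic
point lies in $\varphi(U)$, and gives a point $\gamma(T)\in U(k(T))$.
Every $g\in A$ is a quotient of two elements of $B$, with denominator
non-zero at $x$. Therefore $g(\gamma(T))=\tau_T(g)(x)$ for all
$g\in A$. It follows that, for nilpotent $S$,
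\begin{equation}\label{orbit}
\Phi_S(\gamma(T))=\gamma(T+S).
\end{equation}
Indeed, both sides are points of $U$ at which each $g\in B$ takes the
value $\tau_{T+S}(g)(x)$.

\smallskip

{\it The limit point.} Apply Theorem \ref{valuative} to $\gamma$ and
$F=k((T^{-1}))$. We obtain $a\in F'^*$ such that $a\cdot\gamma$
extends to the valuation ring $\cO'$ of $F'$. Then
$f(a\cdot\gamma)=a^eP(T)$ lies in $\cO'$, so $\ord a>0$. Write
\[
\frac{\ord a}{\ord T^{-1}}=\frac mr,\qquad m,r>0,\quad \gcd(m,r)=1.
\]
Enlarge $F'$ so that it contains $\sigma$ with $\sigma^r=T^{-1}$.
Then $\sigma^m/a$ is a unit, and the point
\[
\kappa(\sigma):=\sigma^m\cdot\gamma(\sigma^{-r})\in Y(k((\sigma)))
\]
extends to $\cO'$. The two pullbacks of this extension to
$\cO'\otimes_{k[[\sigma]]}\cO'$ agree after inverting $\sigma$, hence
they agree, $Y$ being separated. By flat descent,
$\kappa\in Y(k[[\sigma]])$. Set $y:=\kappa(0)$.

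Let $\zeta$ be the universal point of $\mu_r$. The identity
$\kappa(\zeta\sigma)=\zeta^m\cdot\kappa(\sigma)$ holds after
inverting $\sigma$, hence it holds also at $\sigma=0$. Since $m$ and
$r$ are coprime, the group scheme $\mu_r$ fixes $y$.

\smallskip

{\it The inequality $mw\leq r$.} Let $u=1+\eps\in k[\eps]/(\eps^N)$.
By \eqref{orbit} and \eqref{commute},
\begin{equation}\label{key}
u^m\cdot\kappa(u^{-1}\sigma)=\sigma^m\cdot\gamma(u^r\sigma^{-r})
=\Phi_{(u^r-1)\sigma^{mw-r}}(\kappa(\sigma)).
\end{equation}
If $mw\geq r$, the two outer terms are defined over
$k[[\sigma]][\eps]/(\eps^N)$. They are equal there, by separatedness,
and we may set $\sigma=0$. For $mw>r$ we obtain $u^m\cdot y=y$, for
every $N$. This is impossible, because the stabilizer of $y$ is
finite. Therefore $mw\leq r$.

\smallskip

{\it The inequality $r\leq w$.} The order of $y$ is a multiple of
$r$, so it is at least $w$. By assumption, $Y$ is smooth at $y$, and
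its complete local ring $\oo$ at $y$ is a power series ring over $R$.
The action of $\mu_r$ on the infinitesimal neighbourhoods of $y$
gives a formal grading of $\oo$ by $\Z/r$. For large $M$, the
function $\pi^Mz_i$ lies in $A$, and it has degree $w_i$ modulo $r$.

The homomorphism $q$ of Lemma \ref{fixed} is an $R$-point of $Y$. Its
generic point lies in $W_K$, so $q(\pi^Mz_i)\neq0$ for some $i$. Then
$r$ divides $w_i$, and $r\leq w$.

\smallskip

The two inequalities give $m=1$ and $r=w$. At $\sigma=0$, equation
\eqref{key} now reads $u\cdot y=\Phi_{u^w-1}(y)$, that is, $u*y=y$.
\qed

\subsection{Proof of Step 3: homogeneous coordinates}

This step is purely local. We state it separately, since it will be
used again for holomorphic families.

\begin{proposition}\label{local}
Let $R$ be complete, with $k$ algebraically closed, and let $\oo$ be
a power series ring in $n$ variables over $R$. Let
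$z_1',\dots,z_n'\in\oo[1/\pi]$ be elements whose Jacobian is a unit
of $\oo[1/\pi]$. Assume that the formal multiplicative group acts on
$\oo$, through an $R$-algebra homomorphism
$\alpha:\oo\to\oo[[\eps]]$, and that
\[
\alpha(\m)\subset\m[[\eps]],\qquad \alpha(z_i')=(1+\eps)^{w_i}z_i'.
\]
Then $K[z']\cap\oo$ is a polynomial ring $R[x_1,\dots,x_n]$, where
$x_i$ is a weighted homogeneous polynomial in $z'$ of weight $w_i$.
\end{proposition}

\noindent{\bf Proof:}
We start by constructing a formal grading in which the elements
$\pi^Mz_i'\in\oo$, for large $M$, are homogeneous of non-zero degree.
The formal group acts on each $\oo/\m^N$. If $k$ has characteristic
$p>0$, choose a power $\ell>w$ of $p$. Since $p$ is nilpotent in
$\oo/\m^N$, the action restricts to $\mu_\ell$, and gives a grading
by $\Z/\ell$. If $k$ has characteristic zero, then $R=k[[\pi]]$. The
coefficient of $\eps$ in $\alpha$ is an $R$-linear derivation, and
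its generalized eigenspaces give a grading by the additive group of
$k$. In both cases $\pi^Mz_i'$ has degree $w_i\neq0$.

By Lemma \ref{fixed}, there is $q:\oo\to R$ with $q(z_i')=0$ for all
$i$. Let $I:=\ker q$ and $M_N:=\oo/I^N$. This is a free $R$-module of
finite rank. By the assumption on the Jacobian, the $z_i'$ form a
basis of $(I/I^2)\otimes K$. Therefore
\[
M_N\otimes K=K[z']/(z')^N,\qquad
\oo=\varprojlim M_N\subset K[[z']].
\]

We claim that $\alpha(I)\subset I[[\eps]]$. The homomorphisms
$q\circ\alpha$ and $q$ from $\oo$ to $R[[\eps]]$ agree modulo $\eps$.
If they agree modulo $\eps^j$, the coefficient of $\eps^j$ in their
difference is an $R$-derivation at $q$. It vanishes on all $z_i'$,
hence it is zero. Thus $q\circ\alpha=q$, which proves the claim.

It follows that the coefficient of $\eps^j$ in $\alpha$ acts on the
lattice $M_N$. On the part of weight $d$ of $M_N\otimes K$ it is the
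multiplication by $\binom dj$. For any $d_0$, the matrix
$\big(\binom dj\big)_{0\leq d,j\leq d_0}$ is unitriangular. Hence the
projection to the part of weight $d$ is an integral combination of
these operators, and it preserves $M_N$. Passing to the limit, we
find that {\it the weighted homogeneous components of an element of
$\oo\subset K[[z']]$ belong to $\oo$.}

We can therefore lift a homogeneous basis of $I/I^2$ to homogeneous
elements $x_1,\dots,x_n\in I$, of weights $w_1,\dots,w_n$. Then
$\oo=R[[x]]$. The weights are positive, so the $x_i$ are polynomials
in $z'$, and $K[x]=K[z']$. Finally,
$K[z']\cap\oo=K[x]\cap R[[x]]=R[x]$. \qed

\subsection{Proof of Step 4: the isomorphism}\label{end}

Let $y$ be the point of Proposition \ref{infinity}, and $\oo$ the
complete local ring of $Y$ at $y$. The $z'_i$ of \eqref{shifted} are
\'etale coordinates on $Y_K$, so Proposition \ref{local} applies to
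the shifted action. Since $Y_k$ is integral, the map
$A/\pi A\to\oo/\pi\oo$ is injective. This gives $A=K[z]\cap\oo$, and
hence $A=R[x_1,\dots,x_n]$.

By Lemma \ref{translation}, $\tau_1$ is an automorphism of $A$, with
inverse $\tau_{-1}$. It maps $z'_i$ to $z_i$. Therefore the elements
$\tau_1(x_i)$ generate $A$ freely, and they are homogeneous for the
original grading. This is the first assertion of $(\star)$.

Consider the equivariant morphism $\psi:Y\to\Spec A=\A^n_R$. It is an
open immersion on $Y_K$, and a local isomorphism at $\eta$, by
\eqref{B}. Theorem \ref{purity}, applied to \'etale charts of $Y$,
shows that $\psi$ is \'etale. As $Y$ is separated, the diagonal is
open and closed in $Y\times_{\A^n_R}Y$. Its complement is flat over
$R$ and has empty generic fibre, so it is empty. Thus $\psi$ is an
\'etale monomorphism, that is, an open immersion.

The image of $\psi$ avoids the origin, because all stabilizers in $Y$
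are finite. We have obtained an open immersion $[Y/\Gm]\to\Pw_R$ of
proper stacks. Its target is connected, hence it is an isomorphism.
This finishes the proof of Theorem \ref{main}. \qed

\section{Nondeformability of weighted projective spaces}

\subsection{Degenerations of polynomial rings}

\begin{corollary}\label{rings}
Let $A=\bigoplus_{d\geq0}A_d$ be a flat, finitely generated graded
$R$-algebra, such that $A\otimes K$ is a polynomial ring with weights
$\mathbf w$, and $A\otimes\bar k$ is a domain. Then either $A$ is a
polynomial ring with weights $\mathbf w$, or $\Spec(A\otimes\bar k)$
is singular along a one-dimensional orbit of order at least $w$. In
particular, its vertex is never an isolated singular point.
\end{corollary}

\noindent{\bf Proof:}
The complement $Y$ of the vertex in $\Spec A$ is a Seifert family. If
the second alternative fails, then $A':=\Gamma(Y,\cO)$ is a
polynomial ring, by Theorem \ref{main}. The maps $A_d\to A'_d$ are
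maps of free modules of the same rank. They are injective modulo
$\pi$, because $A\otimes k$ is a domain. Hence $A=A'$. \qed

\subsection{Tame stacks}

\noindent{\bf Proof of Theorem \ref{tame}:}
The stack $\cX$ is regular, so $\cO(1)$ extends from the generic
fibre to a line bundle on $\cX$. Let $Y\to\cX$ be the corresponding
$\Gm$-torsor, so that $Y_K=W_K$. It is smooth and separated over $R$.
By Zariski's connectedness theorem, applied to the coarse space,
$\cX_k$ is geometrically connected. Hence $Y_k$ is geometrically
integral. To apply Theorem \ref{main}, it remains to show that $Y$ is
an algebraic space, that is, that its stabilizers are trivial.

A non-trivial finite linearly reductive group scheme over an
algebraically closed field contains $\mu_\ell$ for some prime $\ell$
(\cite[Section 2]{AOV}). Consider the stack $\mathcal H$ of
representable morphisms $B\mu_\ell\to Y$. It is open in the stack of
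all morphisms, hence algebraic and locally of finite type over $R$
(\cite[Theorem 1.2]{HR}). The obstructions to deforming such a
morphism $g$ lie in $\operatorname{Ext}^1(g^*\mathbb L_{Y/R},J)$,
with $J$ quasi-coherent (\cite{Olsson}). These groups vanish, because
$\mathbb L_{Y/R}$ is perfect of amplitude $[0,1]$ and $\mu_\ell$ is
linearly reductive. Thus $\mathcal H$ is smooth over $R$. Its generic
fibre is empty, since $Y_K$ is a scheme. Therefore $\mathcal H$ is
empty. \qed

\subsection{Holomorphic families of orbifolds}

A holomorphic family is not algebraic a priori. We show that its cone
has enough homogeneous functions for the same argument to apply.

\medskip

\noindent{\bf Proof of Theorem \ref{orbifold}:}
{\it The cone.} The family $\cX\to\Delta$ is differentiably trivial.
The obstruction to extracting a root of order $\sum w_i$ from its
relative anticanonical bundle is topological, and it vanishes on a
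general fibre. Let $L$ be such a root. For $s\neq0$ it restricts to
$\cO(1)$, since $\operatorname{Pic}\Pw=\Z$. By topological
triviality, all stabilizers of $\cX$ act faithfully on $L$. Hence the
complement $Y$ of the zero section in $L^{-1}$ is a manifold, with a
submersion to $\Delta$ and a proper action of $\C^*$. Its fibres are
connected, and $Y_s\cong W$ for $s\neq0$. The complex space
$X:=Y/\C^*$ is proper over $\Delta$.

By Grauert's theorems, the functions of weight $d$ on $Y$ form a
locally free sheaf $\cA_d$ on $\Delta$. Outside a discrete set, its
fibre at $s$ is the space of functions of weight $d$ on $Y_s$. Choose
sections $z_i$ of $\cA_{w_i}$ which are coordinates on one general
fibre. After shrinking $\Delta$, their monomials span the functions
of weight at most $w$ on $Y_s$, for all $s\neq0$. Then the $z_i$
identify $Y\setminus Y_0$ with $W\times(\Delta\setminus0)$.

Let $R:=\C\{s\}$, let $A$ be the direct sum of the stalks of the
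$\cA_d$ at $0$, and let $v$ be the order of vanishing along $Y_0$.
Comparing the ranks, we find $A\otimes K=K[z]$, and therefore
$A=\{f\in K[z]:v(f)\geq0\}$.

\smallskip

{\it The functions from $A$ have generic rank $n$ on $Y_0$.} Let
$\rho$ be this rank. Near a general point of $Y_0$, every element of
$A_d/sA_d$ is the product of a fixed non-vanishing function of weight
$d$ and a function of $\rho-1$ local coordinates of weight zero.

The order of vanishing of a non-zero element at this point is $O(d)$.
Indeed, a fixed power of it is a section of the $d$-th power of a
fixed line bundle on the compact space $X_0$. On a resolution of
$X_0$, its divisor has volume $O(d)$ for a Gauduchon metric, and the
volume bounds the multiplicities.

We obtain $\dim A_d/sA_d=O(d^{\rho-1})$. On the other hand, this
dimension is the number of monomials of weight $d$. Hence $\rho=n$.

\smallskip

{\it An algebraic model.} Choose a finitely generated graded
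subalgebra $B\subset A$, of generic rank $n$ on $Y_0$, with
$B\otimes K=K[z]$. Since $R$ is excellent and $A$ is normal, we may
assume that $B$ is normal. The ideal $\p=B\cap sA$ has height one,
because $\dim B/\p\geq n$. Thus $B_\p$ is the valuation ring of $v$,
as in \eqref{B}, and $\Spec B$ is smooth over $R$ at $\p$.

After shrinking $\Delta$, the algebra $B$ defines a complex space $V$
over $\Delta$ and a map $\varphi:Y\to V$. Let $U\subset Y$ be the set
where $\varphi$ is a local biholomorphism. It contains a dense
Zariski open subset of $Y_0$. The map $\varphi$ is open on $U$ and
injective outside $Y_0$, hence it is injective on $U$. Therefore
$X_0\dashrightarrow\Proj B/\p$ is bimeromorphic, and
$\varphi(U\cap Y_0)$ contains a dense Zariski open subset $Z$ of
$\Spec B/\p$.

The proof of Lemma \ref{translation} uses only \eqref{B}. After a
ramified base change of the disc, it provides $c$ and $\tau_T$. The
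vector field $D:=c\,\partial/\partial z_n$ maps $B$ to $A$, so it is
holomorphic on $U$. By the Hartogs theorem, it is holomorphic on $Y$.

\smallskip

{\it The fixed point.} Choose $x\in U$ with $\varphi(x)\in Z$, and
$f\in B$ of weight $e$, such that $P(T)=\tau_T(f)(x)$ is
non-constant. The polynomial curve defined by
$g\mapsto\tau_T(g)(x)$ lies in $Z$ for all but finitely many $T$. It
lifts to an integral curve $\gamma(T)$ of $D$ in $U\cap Y_0$.

Since $X_0$ is bimeromorphic to $\Proj B/\p$, the projection of
$\gamma$ to $X_0$ extends holomorphically to $T=\infty$. Locally,
$X_0$ is the quotient of a slice in $Y_0$ by a finite group. Hence,
after a ramified base change at $T=\infty$, there is a function $a$
on the punctured disc such that $a\cdot\gamma$ extends
holomorphically. As $a^eP(T)$ is holomorphic, $a$ extends too, with a
zero. Therefore $\kappa(\sigma)=\sigma^m\cdot\gamma(\sigma^{-r})$ is
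holomorphic at $\sigma=0$, for some coprime $m,r>0$.

From $\kappa(\zeta\sigma)=\zeta^m\cdot\kappa(\sigma)$ we see that
$\mu_r$ fixes $y:=\kappa(0)$. The fixed locus of $\mu_r$ is
submersive over $\Delta$, so $r$ divides some $w_i$, and $r\leq w$.
Let $\xi$ be the vector field generating the $\C^*$-action.
Differentiating $\kappa$, we obtain
\[
\sigma\,\frac{d\kappa}{d\sigma}
=m\,\xi(\kappa)-r\,\sigma^{mw-r}D(\kappa).
\]
Since $\xi(y)\neq0$, this gives $mw\leq r$. Hence $m=1$, $r=w$, and
the vector field
\[
E:=\xi-wD=\sum_i w_iz_i'\,\frac{\partial}{\partial z_i'}
\]
vanishes at $y$.

\smallskip

{\it The isomorphism.} Apply Proposition \ref{local} to the complete
local ring $\oo$ of $Y$ at $y$, over $\C[[s]]$, with
$\alpha=(1+\eps)^E$. The Jacobian of the $z_i'$ vanishes only along
$Y_0$, so it is a unit of $\oo[1/s]$. The map $A/sA\to\oo/s\oo$ is
injective, hence $A\otimes_R\C[[s]]=\C((s))[z]\cap\oo$. Applying
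$\tau_1$ as in Subsection \ref{end}, we find that this algebra is
freely generated by homogeneous elements of weights $w_1,\dots,w_n$.
By faithful flatness, the same is true for $A$.

After shrinking $\Delta$, the generators of $A$ define an equivariant
map $\psi:Y\to\C^n\times\Delta$, which is an open embedding outside
$Y_0$. Its Jacobian can vanish only on the irreducible divisor $Y_0$,
and it does not vanish identically there, because $\rho=n$. Thus
$\psi$ is a local biholomorphism, and therefore an open embedding.
The image of $Y_0$ avoids the origin, since the stabilizers are
finite. It is closed in $W$, since $X_0$ is compact. We conclude that
$Y_0\cong W$ and $\cX_0\cong\Pw$. \qed

{\small
\begin{thebibliography}{LMB}

\bibitem[AOV]{AOV} D. Abramovich, M. Olsson, A. Vistoli, {\em Tame
stacks in positive characteristic}, Ann. Inst. Fourier {\bf 58}
(2008), 1057--1091.

\bibitem[HR]{HR} J. Hall, D. Rydh, {\em Coherent Tannaka duality and
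algebraicity of Hom-stacks}, Algebra Number Theory {\bf 13} (2019),
1633--1675.

\bibitem[HK]{HK} F. Hirzebruch, K. Kodaira, {\em On the complex
projective spaces}, J. Math. Pures Appl. {\bf 36} (1957), 201--216.

\bibitem[Hw]{Hwang} J.-M. Hwang, {\em Nondeformability of the complex
hyperquadric}, Invent. Math. {\bf 120} (1995), 317--338.

\bibitem[HM]{HM} J.-M. Hwang, N. Mok, {\em Rigidity of irreducible
Hermitian symmetric spaces of the compact type under K\"ahler
deformation}, Invent. Math. {\bf 131} (1998), 393--418.

\bibitem[Iv]{Iversen} B. Iversen, {\em A fixed point formula for
action of tori on algebraic varieties}, Invent. Math. {\bf 16}
(1972), 229--236.

\bibitem[KS]{KS} K. Kodaira, D. C. Spencer, {\em On deformations of
complex analytic structures, II}, Ann. of Math. {\bf 67} (1958),
403--466.

\bibitem[LMB]{LMB} G. Laumon, L. Moret-Bailly, {\em Champs
alg\'ebriques}, Springer, 2000.

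\bibitem[LZ]{LZ} C. Li, Z. Zhou, {\em Minimal log discrepancy and
orbifold curves}, preprint, 2025.

\bibitem[Li]{Li} M.-L. Li, {\em Nondeformability of Moishezon
manifolds with nonnegative Kodaira dimension}, arXiv:2609.23538.

\bibitem[MS]{MS} S. Mori, H. Sumihiro, {\em On Hartshorne's
conjecture}, J. Math. Kyoto Univ. {\bf 18} (1978), 523--533.

\bibitem[Ol]{Olsson} M. Olsson, {\em Deformation theory of
representable morphisms of algebraic stacks}, Math. Z. {\bf 253}
(2006), 25--62.

\bibitem[Si]{Siu} Y.-T. Siu, {\em Nondeformability of the complex
projective space}, J. Reine Angew. Math. {\bf 399} (1989), 208--219;
errata, {\bf 431} (1992), 65--74.

\bibitem[St]{Stacks} The Stacks Project Authors, {\em The Stacks
Project}.

\bibitem[Wa]{Wahl} J. Wahl, {\em A cohomological characterization of
$\PP^n$}, Invent. Math. {\bf 72} (1983), 315--322.

\end{thebibliography}
}

\end{document}
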